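\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
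\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\allowdisplaybreaks

\title{Motion by mean curvature from Glauber-Kawasaki dynamics\\ with speed change: the optimal range of reaction rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glauber-Kawasaki dynamics with speed change on a torus of side $N$ is known to produce mean curvature flow when the rate $K$ of the Glauber part grows at most logarithmically in $N$. For gradient exchange rates we prove this limit for all $1\ll K\ll N$, and show that it can fail when $K$ is proportional to $N$. The obstruction is a translation of the interface with an explicit velocity. In the frame moving with this velocity, the limit holds for $K\ll N^{4/3}$ if $d\ge3$, which is again optimal, and for $K\le N^{4/3-\de}$ if $d=2$. The convergence continues past singularities of the flow. The proof combines a Boltzmann-Gibbs principle that is local in space and time with a stochastic barrier argument.
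\end{abstract}

\section{Introduction}

Consider particles on the discrete torus $\T_N^d$, $d\ge2$, evolving with the generator
\[
L_N=N^2L_K+KL_G .
\]
The Kawasaki part $L_K$ exchanges the occupations of neighboring sites, and the Glauber part $L_G$ creates and removes particles. For fixed $K$ the expected equation for the density is $\partial_t\rho=\Delta P(\rho)+Kf(\rho)$; see \cite{DFL} for the simple exclusion. If $f$ is bistable and balanced and $K$ is large, solutions form an interface $\Gamma_t$ of width $K^{-1/2}$. It moves by
\begin{equation}\label{MCF}
V=\lambda_0\kappa ,
\end{equation}
where $V$ is the normal velocity and $\kappa$ is the sum of the principal curvatures.

Funaki, van Meurs, Sethuraman and Tsunoda \cite{FMST}, following \cite{FT,EFHPS}, derived \eqref{MCF} from the particle system with configuration-dependent exchange rates. Their theorem requires $K\le\de(\log N)^{\si/2}$ for some $\si\in(0,1)$, and holds while $\Gamma_t$ is smooth. Funaki \cite{F} reached $K\le\de\log N$ and also treated non-gradient rates. The logarithm comes from Gronwall's lemma in the relative entropy method of \cite{Y}. For the simple exclusion, Bonaventura \cite{Bon} and Katsoulakis and Souganidis \cite{KS} allow $K$ to be a small power of $N$, by means of correlation functions, and \cite{KS} goes past singularities. Obtaining a power of $N$ in the presence of speed change is raised as a problem in \cite[Section 1.4]{FMST}.

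Our aim is to find the true range of $K$. The following heuristic predicts the answer. The interface is $\ell=N/\sqrt K$ lattice sites wide, and a relative correction of size $\ell^{-j}$ to the reaction term gives it an extra speed $\sqrt K\ell^{-j}$. This equals $K/N$ for $j=1$ and $K^{3/2}/N^2$ for $j=2$. We show that the first correction only translates the interface, whereas the second can change its law of motion.

\subsection{The Glauber-Kawasaki dynamics}

For $\eta\in\{0,1\}^{\T_N^d}$, let $\eta^{x,y}$ be the result of exchanging $\eta_x$ and $\eta_y$, let $\eta^x$ be the result of flipping $\eta_x$, and let $\tau_x$ be the shift. Set
\[
L_KF=\sum_{\text{bonds }\{x,y\}}c_{x,y}\,\{F(\eta^{x,y})-F(\eta)\},\qquad
L_GF=\sum_x\tau_xc\;\{F(\eta^x)-F(\eta)\}.
\]
Here $c=c^+(1-\eta_0)+c^-\eta_0$, where $c^\pm\ge0$ are local and do not depend on $\eta_0$. Write $\nu_\rho$ for the Bernoulli measure, and put $g=(1-2\eta_0)c$ and $f(\rho)=E^{\nu_\rho}[g]$. The assumptions are those of \cite{FMST}.
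\begin{itemize}
\item[(1)--(4)] The rates $c_{x,y}=c_{y,x}$ are positive, translation invariant, local, and independent of $(\eta_x,\eta_y)$.
\item[(5)] There are local functions $h_i$ with $c_{0,e_i}(\eta_0-\eta_{e_i})=h_i-\tau_{e_i}h_i$.
\item[(6)] $P(\rho):=E^{\nu_\rho}[h_i]$ is the same for all $i$.
\item[(BS)] $f$ has exactly three zeros, $0<\a_1<\a_*<\a_2<1$. They satisfy $f'(\a_1),f'(\a_2)<0<f'(\a_*)$, and $\int_{\a_1}^{\a_2}fP'=0$.
\end{itemize}
Let $\partial_xh$ be the value of $h$ at $\eta_x=1$ minus its value at $\eta_x=0$. Apply $E^{\nu_\rho}\partial_x$ to (5), and use (4) and the locality of $h_i$. This gives
\begin{equation}\label{dh}
E^{\nu_\rho}[\partial_xh_i]=\mathbf 1_{\{x=0\}}P'(\rho),\qquad P'(\rho)=E^{\nu_\rho}[c_{0,e_i}]>0 .
\end{equation}
With $W(\rho)=\int_\rho^{\a_2}fP'$ and $b(\rho)=\sum_{x\in\Z^d}x\,E^{\nu_\rho}[\partial_xg]$, define
\[
\lambda_0=\frac{\int_{\a_1}^{\a_2}P'\sqrt W}{\int_{\a_1}^{\a_2}\sqrt W},\qquad
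\bar b=\frac{\int_{\a_1}^{\a_2}b\sqrt W}{\int_{\a_1}^{\a_2}\sqrt W}\in\R^d .
\]
If $c$ is invariant under the reflection $x\mapsto-x$, then $b\equiv0$.

\begin{exa}\label{ex}\rm
Take $c_{x,y}\equiv1$. Both choices below give $f(\rho)=-(\rho-\frac14)(\rho-\frac12)(\rho-\frac34)$, so that all assumptions hold.

(a) Let $c^+=\eta_{e_1}\eta_{e_2}+\frac3{32}$ and $c^-=\frac{19}{32}-\frac12\eta_{e_1}$, a case of \cite[Example 1.2]{FMST}. Then $b(\rho)\cdot e_2=\rho(1-\rho)$, so $\bar b\ne0$.

(b) For an integer $M\ge2$ let $\Theta=\sum_{i=1}^d(\eta_{Me_i}-\eta_{-Me_i})(\eta_{(M+1)e_i}-\eta_{-(M+1)e_i})$, and
\[
c^+=\frac{\eta_{e_1}\eta_{e_2}+\eta_{-e_1}\eta_{-e_2}}2+\frac3{32}-\frac\Theta{32d},\qquad
c^-=\frac{19}{32}-\frac{\eta_{e_1}+\eta_{-e_1}}4+\frac\Theta{32d}.
\]
These rates are positive and reflection invariant.
\end{exa}

\subsection{Main result: the hydrodynamic limit}

Let $\eta^N(t)$ be the process with initial law $\mu^N$, and let $\a^N(t)=N^{-d}\sum_x\eta^N_x(t)\de_{x/N}$. Fix $u_0\in C^4(\T^d)$ with $0<u_0<1$, and let $\nu_0^N$ be the product measure with means $u_0(x/N)$. We assume a bound on the relative entropy:
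\begin{itemize}
\item[(IC)] $H(\mu^N|\nu_0^N)=O(N^{d-\kappa_0}K^{-d/2})$ for some $\kappa_0\in(0,\frac12]$.
\end{itemize}
This holds for every $K$ if $\mu^N=\nu_0^N$. When $K=N^{o(1)}$, it is the entropy condition of \cite{FMST}.

Past singularities we use the level set flow, in the following form \cite[Sections 7 and 8]{HW}, which goes back to Ilmanen \cite{I}. A \emph{strong barrier} is a smooth family of closed regions $U_t$, $t_0\le t\le t_1$, whose signed distance function $\fd$ (negative inside) satisfies $\partial_t\fd>\lambda_0\Delta\fd$ on $\partial U_t$. A closed set $Z\subset[0,\infty)\times\T^d$ is a \emph{weak set flow} if every strong barrier that is disjoint from $Z$ at time $t_0$ stays disjoint from it. The level set flow of a closed set is the largest weak set flow starting in that set. Let $Z^1$ and $Z^2$ be the level set flows of $\{u_0\le\a_*\}$ and $\{u_0\ge\a_*\}$.

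\begin{thm}[Hydrodynamic limit]\label{main}
Assume {\rm(1)--(6), (BS), (IC)} and $K\to\infty$. Suppose that
\[
K=o(N^{4/3})\ \text{ if }d\ge3,\qquad K\le N^{4/3-\de_0}\ \text{ for some }\de_0>0\text{ if }d=2 .
\]
Let $t>0$ and $\{i,j\}=\{1,2\}$, and let the support of $\phi\in C(\T^d)$ be disjoint from $Z^j_t$. Then
\[
\Big\lan\a^N(t),\phi\Big(\cdot+\frac KNt\,\bar b\Big)\Big\ran\longrightarrow\a_i\int_{\T^d}\phi\qquad\text{in probability}.
\]
\end{thm}

Suppose that $\nabla u_0\neq0$ on $\Gamma_0=\{u_0=\a_*\}$ and that \eqref{MCF} has a classical solution $\Gamma_t$ on $[0,T]$. Then $Z^1_t$ and $Z^2_t$ are the closures of the two sides of $\Gamma_t$. Let $\chi_{\Gamma_t}$ equal $\a_i$ on the side $Z^i_t$. Since $\Gamma_t$ is Lebesgue null, we obtain the following.

\begin{cor}\label{cor}
In this situation, for every $d\ge2$ and $t\in(0,T]$, if $K\to\infty$ and $K/N\to\vartheta\in[0,\infty)$, then $\a^N(t)\to\chi_{\Gamma_t}(v+\vartheta t\bar b)\,dv$ weakly in probability. In particular, the conclusion of \cite[Theorem 1.3]{FMST} holds whenever $1\ll K\ll N$. If $\bar b=0$, it holds in the whole range of Theorem \ref{main}.
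\end{cor}

For Example \ref{ex}(a), with $\Gamma_0$ a sphere, the corollary shows that the limit is not $\chi_{\Gamma_t}$ for small $t>0$ when $K=\vartheta N$, however small $\vartheta>0$ is. So $K=o(N)$ cannot be relaxed to $K=O(N)$ in the class (1)--(6), (BS). The second threshold is sharp as well.

\begin{thm}[Failure at $N^{4/3}$]\label{sharp}
Let $d\ge3$, $u_0(v)=\frac12+\frac18\sin2\pi v_1$ and $\mu^N=\nu_0^N$. Take the rates of Example {\rm\ref{ex}(b)} with $M$ large enough. Then for every $\vartheta>0$ the conclusion of Theorem \ref{main} fails for $K=\vartheta N^{4/3}$: the phase $\a_1$ crosses both components of the flat, stationary interface $\Gamma_0$.
\end{thm}

\subsection{Proof outline for the hydrodynamic limit}

We treat the settings of Theorems \ref{main} and \ref{sharp} together. In the first we put $\varkappa=0$, and in the second $\varkappa=M(M+1)/(8d\ell^2)$. Constants $C,c>0$ do not depend on $N$, $M$ or $\vartheta$, while $C'$ may depend on $M$. We always take $N$ large in terms of all fixed parameters. Distances are measured in the maximum norm, and ``whp'' means with probability tending to $1$.

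\subsubsection{The scale of the interface}

Put $\e=K^{-1/2}$ and $\ell=\e N$. Then $cN^{1/3}\le\ell=o(N)$ and $\ell^{-2}/\e=K^{3/2}/N^2$. From now on $\eta(t)=\eta^N(t/K)$, whose generator is $\cL=\ell^2L_K+L_G$. We identify $\eta$ with the measure $\ell^{-d}\sum_x\eta_x\de_{x/\ell}$ on the torus $\T_\e=\e^{-1}\T^d$. Let $S_t$ be the solution map of
\begin{equation}\label{pde}
\partial_tu=\cA(u):=\Delta P(u)+f(u)+\ell^{-1}b(u)\cdot\nabla u-\varkappa|\nabla u|^2\qquad\text{on }\T_\e .
\end{equation}
We write $\cA'(u)$ for the linearization and $\cA'(u)^*$ for its adjoint. Fix a compact interval $I\subset(0,1)$ whose interior contains $[\a_1,\a_2]$ and the range of $u_0$.

Let $r=N^{-\de}$, where $\de>0$ is small in terms of $d,\kappa_0,\de_0$. Fix an even $\Psi\in C_c^\infty((-1,1)^d)$ with integral $1$ whose moments of orders $1,\dots,\lceil10d/\de\rceil$ vanish. Set
\[
\Psi_r=r^{-d}\Psi(\cdot/r),\qquad\rho(t)=\Psi_r*\eta(t).
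\]
Quantities of size $O(N^{-5d})$ are called \emph{negligible}. If all derivatives of $u$ are bounded uniformly in $N$, then $\Psi_r*u-u$ is negligible. Let $\fg=\log N$ if $d=2$, and $\fg=1$ if $d\ge3$.

The first intermediate result says that the particle system follows \eqref{pde} up to a centered noise and a much smaller bias.

\begin{thm}[Approximation by a perturbed PDE]\label{approx}
There are constants $a\in(0,\frac1{20}]$ and $n_*\in\mathbb N$, and random functions $X_n:\T_\e\to I$, $n\ge n_*$, with $\|X_n\|_{C^4}\le C$, such that
\[
X_{n+1}=S_1X_n+\xi_{n+1}+\xi'_{n+1},\qquad E[\xi_{n+1}|\cG_n]=0,\qquad\|\xi_n\|_{C^4}\le\si,\qquad\|\xi'_n\|_{C^4}\le\fe .
\]
Here $X_n,\xi_n,\xi_n'$ are adapted to a filtration $(\cG_n)$, $\si=\e^{1/2+2a}$, and $\fe=C\ell^{-2}$ if $d\ge3$, $\fe=\si^2$ if $d=2$. For every $T$, in probability,
\[
\|X_{n_*}-S_{n_*}u_0(\e\,\cdot)\|_\infty+\max_{n_*\le n\le TK}\ \sup_{0\le\tau\le1}\|\rho(n+\tau)-S_\tau X_n\|_\infty\longrightarrow0 .
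\]
\end{thm}

Curvature acts on this scale with strength $\e$, and the setting of Theorem \ref{main} gives $\fe=o(\e)$. The noise $\si$ is much larger than $\e$, so pathwise sub- and supersolutions do not suffice. We use a barrier functional which, in expectation, feels the noise only through $\si^2$.

\subsubsection{A local Boltzmann-Gibbs principle}

Call $\phi(s,y)$ \emph{admissible} if, for some $y_0$, we have $|\nabla^j\phi(s,y)|\le e^{-|y-y_0|}$ for $0\le j\le d+5$. Given a solution $u$ of \eqref{pde}, set
\[
\cB_s=\cL\lan\eta,\phi\ran-\lan\cA(u),\phi\ran-\lan\eta-u,\cA'(u)^*\phi\ran ,
\]
with all terms evaluated at time $s$.

\begin{thm}[Boltzmann-Gibbs principle]\label{BG}
Let $u$ be a deterministic solution of \eqref{pde} on $[0,3]$ with values in $I$. Let $t\in[1,3]$ and $\theta\in(0,1)$, and let $\phi$ be deterministic and admissible on $[1,t]$. For every initial law, the event
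\[
\sup_{\frac12\le s\le t}\|\rho(s)-u(s)\|_\infty\le\theta\quad\text{and}\quad\Big|\int_1^t\cB_s\,ds\Big|>C\fg\ell^{-2}+r^{-d-2}(\theta^2+\ell^{-d})
\]
has probability at most $2e^{-1/r}$.
\end{thm}

No bound on the initial entropy is needed, so the theorem can be applied afresh at each integer time. The error is quadratic in $\theta$, and this prevents errors from growing from one interval to the next.

\subsection{Discussion}

\paragraph{On the method.} Lemma \ref{static}(b) is a version of the main lemma of Jara and Menezes \cite{JM}, with the P\'olya urn flow of \cite{LP}. For a different approach to entropy bounds with speed change, without reaction, see \cite{LS}. The use of entropies of nested boxes comes from Fritz \cite{Fz}, and a related cutoff appears in \cite{JLQY}. Lemma \ref{lsi} is in the spirit of the martingale method of \cite{LY}. Restarting the PDE on short intervals is familiar from the correlation function method \cite{KS}. Section \ref{s2} uses the phase coordinate of \cite{BSS} and the reduction to smooth barriers of \cite{BS}, and its integrations by parts resemble those of \cite{FLS}. As far as we know, the two thresholds are new even for the simple exclusion.

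\paragraph{On the assumptions.} For $d=2$ the threshold $N$ is sharp, but in the moving frame we lose a factor $N^{\de_0}$ and prove no analogue of Theorem \ref{sharp}. We expect a logarithmic correction to $N^{4/3}$ there. We have not optimized the power of $K$ in (IC). The gradient condition is used in an essential way, so the non-gradient models of \cite{F} are not covered.

\paragraph{Organization of the paper.} Section \ref{s2} deduces Theorems \ref{main} and \ref{sharp} from Theorem \ref{approx}. Section \ref{s3} deduces Theorem \ref{approx} from Theorem \ref{BG}, which is proved in Section \ref{s4}.

\section{Proof of Theorems \ref{main} and \ref{sharp}}\label{s2}

\subsection{Bounds on solutions}

We use three classical facts. Their constants do not depend on $\e$, since solutions can be viewed as periodic solutions on $\R^d$.
\begin{itemize}
\item[(P1)] Let $u$ take values in $I$. Then so does $S_tu$. For $t\ge\frac12$ its values are at distance at least $c$ from $\partial I$, and $\|S_tu\|_{C^j}\le C_j$ for all $j$. If $\|u\|_{C^4}\le C$, then $\|S_tu\|_{C^3}\le C$ for all $t\ge0$.
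\item[(P2)] If $u,\tilde u$ are solutions with bounded $C^2$ norms, then for $t\le3$
\[
(u-\tilde u)_+(t,y)\le C\sup_{y'}e^{-|y-y'|}(u-\tilde u)_+(0,y').
\]
\item[(P3)] Let $u$ be a solution with all derivatives bounded. Let $\phi$ solve $\partial_s\phi+\cA'(u)^*\phi=0$ backward from $\phi(t)=\partial_y^\a\Psi_r(y-\cdot)$, where $|\a|\le4$. For $0\le t-s\le3$ we have $|\nabla^j\phi(s,y')|\le C_jr^{-d-j-4}e^{-|y-y'|}$. If $t-s\ge\frac12$, the power of $r$ can be omitted.
\end{itemize}
(P1) follows from the maximum principle and the regularity theory of \cite[Chapters IV and V]{LSU}. (P2) is the maximum principle with an exponential weight for the linear equation solved by $u-\tilde u$. (P3) follows from the Gaussian bounds on the derivatives of the fundamental solution \cite[Chapter 9]{Fr}.

In the rest of this section we work in the moving frame. That is, we replace $X_n$ by $X_n(\cdot-n\bar b/\ell)$, and $b$ by $b-\bar b$ in \eqref{pde}. The recursion of Theorem \ref{approx} is preserved, and now $\int_{\a_1}^{\a_2}b\sqrt W=0$.

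\begin{lem}[Generation of a phase]\label{gen}
Let $\a_1<\bar\a<\a_*$ and $n_1=\lceil\bar C\log(1/\e)\rceil$, with $\bar C$ large in terms of $\bar\a$. Suppose that $X_n\le\bar\a$ on the ball of radius $\e^{-3/4}$ about $y$. Then $X_{n'}(y)\le\bar\a$ for $n\le n'\le n+n_1$, and $X_{n+n_1}(y)\le\a_1+O(\si)$. Also, $X_n\ge\a_1-O(\si)$ everywhere if $n\ge n_*+n_1$.
\end{lem}

\begin{proof}
Compare with constant solutions by (P2). If $X_n\le m$ on a ball, where $m$ is a constant, then $X_{n+1}\le S_1m+3\si$ on the concentric ball whose radius is smaller by $\e^{-1/2}$. The map $m\mapsto S_1m$ contracts $[\min I,\bar\a]$ towards $\a_1$ at a geometric rate. Iterating gives the upper bounds, and the lower bound is proved in the same way.
\end{proof}

\subsection{Stochastic barriers}

With $\psi_0=\sqrt{2W}$, and integrals over $[\a_1,\a_2]$, put
\[
c_1=\frac{\int P'}{\int\psi_0},\qquad c_2=\frac{\int\psi_0^2/(2P')}{\int\psi_0}.
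\]

\begin{prop}\label{bar}
There is a constant $C_*$, independent of $M$ and $\vartheta$, with the following property. Let $A_1>C_*\limsup\fe/\e$ and $0\le A_2\le\varkappa/\e$ be constants. Let $\fd$ be smooth on $[t_0,t_1]\times\T^d$, and suppose that for some $\de_1>0$
\begin{equation}\label{strict}
|\nabla\fd|=1,\qquad\partial_t\fd-\lambda_0\Delta\fd\ge\de_1+c_1A_1-c_2A_2\qquad\text{on }\{|\fd|\le\de_1\},
\end{equation}
where $|\nabla\fd|$ is the Euclidean length. Let $n_0=\max(n_*,\lceil t_0K\rceil)$ and $\bar\a\in(\a_1,\a_*)$. Assume that whp $X_{n_0}(y)\le\bar\a$ wherever $\fd(t_0,\e y)\le\de_1$. Then for each $\de_2>0$, whp,
\[
X_n(y)\le\bar\a\quad\text{whenever }n_0\le n\le t_1K\text{ and }\fd(n/K,\e y)\le-\de_2 .
\]
\end{prop}

\begin{proof}
In Steps 1 and 2, $C$ and $c$ may depend on $\fd,\de_1,A_1,A_2$. They do not depend on the large constant $\b$ introduced below, unless they are written $C_\b$.

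\emph{Step 1: the functional.} Let $m=\e^{1+2a}$ and $u_2=(\a_*+\a_2)/2$. Fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $0$ below $\a_*$ and to $1$ above $u_2$. For $u\in(\a_1,1]$ define
\[
w=m\chi\Big(1-\e^a\operatorname{arsinh}\frac{u-\a_2}{\sqrt m}\Big),\quad
\psi=\sqrt{2W+w},\quad z=\int_{\a_*}^u\frac{P'}\psi,\quad\ga=\frac{\psi'}{P'} .
\]
Thus $z$ is a phase coordinate and $d\psi/dz=\ga\psi$. The following are read off from the definitions.
\begin{itemize}
\item $\ga$ is bounded, $0\le w\le2m$, and $f\psi=-\ga\psi^2+\psi w'/(2P')$.
\item On $(\a_1,\a_*]$ we have $w=0$ and $\ga=\ga_1+O(u-\a_1)$, where $\ga_1=(|f'(\a_1)|/P'(\a_1))^{1/2}$. Hence $\psi\asymp u-\a_1\asymp e^{\ga_1z}$ there.
\item On $[\a_*,1]$ we have $\psi^2\asymp m+(u-\a_2)^2$, so $z(1)\le C\log(1/\e)$.
\item $|w'|\le Cm$ on $[\a_*,u_2]$, and $\psi w'\le-c\e^{1+3a}$ on $[u_2,1]$.
\end{itemize}
Let $G(u)=\int_{\a_1}^u\psi e^{\b z}$ for $u>\a_1$, and $G=0$ otherwise. Since $\log(\psi^2/P')$ has a bounded $z$-derivative,
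\begin{equation}\label{G}
G=\frac{\psi^2e^{\b z}}{\b P'}\big(1+O(1/\b)\big),\qquad G'=\psi e^{\b z},\qquad G''=(\b+\ga)P'e^{\b z}.
\end{equation}
Define $R$ by $e^{-2\ga_1R}=m$, let $\ga_2=(2-a)\ga_1$, and set
\[
\zeta(t,y)=\frac1{\ga_2}\log\Big(e^{\ga_2\fd(\e^2t,\e y)/\e}+e^{-\ga_2R}\Big),\qquad q=e^{-\ga_2(\zeta+R)},\qquad p=1-q .
\]
For a function $X:\T_\e\to[0,1]$ put
\[
s=z(X)-\zeta,\qquad\cF(t,X)=\int_{\T_\e}G(X)e^{-\b\zeta}\,dy,
\]
with $s=-\infty$ where $X\le\a_1$.

Where $s\ge0$ we have $z\ge-R$, and so $\psi\ge c\sqrt m\gg\si\gg\e$. Suppose that $\|\nabla X\|_\infty\le C$. On the ball of radius $\e$ about a point with $s\ge0$, the function $s$ varies by $o(1)$. By \eqref{G}, $\cF\ge\e^{d+2}e^{\b s}$ at that point. Therefore
\begin{equation}\label{s1}
\cF\le\e^{-d-4}\quad\Longrightarrow\quad s\le s_1:=\frac{2d+6}\b\log\frac1\e\ \text{ everywhere}.
\end{equation}
We take $\b$ so large that $e^{\ga_2s_1}\le\e^{-a/2}$.

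\emph{Step 2: dissipation.} We claim that, for $\b$ large and every $X\in C^2$ with $s\le s_1$,
\begin{equation}\label{diss}
\int\Big[G'(X)\big(\cA(X)+\e A_1\big)-\b G(X)\partial_t\zeta\Big]e^{-\b\zeta}\le C_\b\e^{-d}-c\e^{1+3a}\int e^{\b s}.
\end{equation}
We first rewrite the left side by adding integrals of divergences. The vector fields vanish to high order at $X=\a_1$, so there are no boundary terms.

For the diffusion and reaction terms, use $\nabla P(X)=\psi\nabla z$, integrate by parts, and add $\int\operatorname{div}(e^{\b s}\psi^2\nabla\zeta)=0$. This gives
\begin{equation}\label{id}
\int e^{\b s}\psi\big(\Delta P(X)+f(X)\big)=\int e^{\b s}\Big[\psi^2\Big(\Delta\zeta-\ga(1-|\nabla\zeta|^2)-(\b+\ga)|\nabla s|^2\Big)+\frac{\psi w'}{2P'}\Big].
\end{equation}

The drift term vanishes in the setting of Theorem \ref{sharp}. In that of Theorem \ref{main} we have $\ell^{-2}=o(\e)$. The function $k_b(u)=\int_{\a_1}^u\psi_0b$ vanishes at $\a_1$ and $\a_2$, so $|k_b|\le C\psi^2$. Write
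\[
\psi b\cdot\nabla X=\operatorname{div}k_b(X)+(\psi-\psi_0)b\cdot\nabla X,
\]
integrate the first term by parts, and use $\psi(\psi-\psi_0)\le w\le\psi^2$ in the second. The drift then contributes at most $C\ell^{-1}\int e^{\b s}(\b\psi^2|\nabla s|+m)$.

Next define
\[
\Upsilon=\psi_0\Big(1-\frac{\lambda_0}{P'}\Big)\Delta\fd+A_1\Big(1-\frac{c_1\psi_0}{P'}\Big)-A_2\Big(\frac{\psi_0^2}{2P'^2}-\frac{c_2\psi_0}{P'}\Big),\qquad k=\int_{\a_1}^u\Upsilon P'\,du .
\]
Here the derivatives of $\fd$ are macroscopic and are evaluated at $(\e^2t,\e y)$. By the definitions of $\lambda_0,c_1,c_2$, the function $k$ vanishes at $u=\a_2$. Hence $|k|\le C\psi$ and $|\nabla_yk|\le C\e\psi$. We subtract the integral of
\begin{equation}\label{null}
\e\operatorname{div}(e^{\b s}k\nabla\zeta)=\e e^{\b s}\Big[\Upsilon\psi|\nabla\zeta|^2+(\b k+\Upsilon\psi)\nabla s\cdot\nabla\zeta+\nabla_yk\cdot\nabla\zeta+k\Delta\zeta\Big].
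\end{equation}

Let $Je^{\b s}$ be the resulting integrand. The term $-(\b+\ga)\psi^2|\nabla s|^2$ absorbs all terms linear in $\psi|\nabla s|$, so $J\le C_\b$ everywhere. The set $\{s<0\}$ therefore contributes at most $C_\b\e^{-d}$. It remains to show that $J\le-c\e^{1+3a}$ on $\{0\le s\le s_1\}$.

On this set $\fd\le\de_1$, because $z\le z(1)$. Where $\fd<-\de_1$, $p$ is exponentially small in $1/\e$. So \eqref{strict} gives, throughout the set, $|\partial_t\zeta|\le C\e$ and
\begin{gather*}
|\nabla\zeta|^2=p^2+O(\e^2),\qquad\Delta\zeta=\ga_2pq+\e p\Delta\fd+O(\e^2),\\
\partial_t\zeta\ge\e p(\lambda_0\Delta\fd+\de_1+c_1A_1-c_2A_2)-O(\e^2).
\end{gather*}
Consider the four terms $\e p\psi^2\Delta\fd$, $-\b Ge^{-\b z}\partial_t\zeta$, $\e A_1\psi$ and $-\varkappa\psi|\nabla X|^2$ of $J$. Use \eqref{G}, the bound $\psi(\psi-\psi_0)\le2m$, and $|\nabla z|^2\ge\frac12|\nabla\zeta|^2-|\nabla s|^2$. Their sum is then at most
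\[
\e\Upsilon\psi-\de_1\e\psi^2/P'+C\e\big(\psi^2/\b+q\psi+\e+\psi^2|\nabla s|^2\big).
\]
Subtracting \eqref{null} replaces $\e\Upsilon\psi$ by $O(\e q\psi+\b\e\psi|\nabla s|+\e^2)$. Now take $\b$ large and apply Young's inequality to the terms linear in $\nabla s$. We obtain
\[
J\le-q\psi^2\big(\ga(1+p)-\ga_2p+o(1)\big)+\frac{\psi w'}{2P'}-c\e\psi^2+C_\b\e^{3/2},
\]
where the $o(1)$ accounts for $\e q\psi$. Note that $\e^{3/2}=o(\e^{1+3a})$.

Fix $u_1\in(\a_1,\a_*)$ such that $\ga\ge(1-\frac a4)\ga_1$ on $(\a_1,u_1]$. If $X\le u_1$, then $w'=0$ and $\ga(1+p)-\ga_2p\ge a\ga_1/4$. Since $z\ge\zeta\ge-R$ and $\ga_2<2\ga_1$, we also have
\[
q\psi^2\ge ce^{-\ga_2(\zeta+R)+2\ga_1\zeta}\ge cm .
\]
So $J\le-cm$. If $X>u_1$, then $\zeta\ge z(u_1)-s_1$, and hence $q\le C\e^{-a/2}m^{1-a/2}=o(\e)$. The term with $q$ is then absorbed by $-c\e\psi^2$. This leaves $J\le-c\e$ if $X\le u_2$, and $J\le-c\e^{1+3a}$ if $X>u_2$. This proves \eqref{diss}.

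\emph{Step 3: iteration.} Now $\b$ is fixed, and constants may depend on it. Let $\cF_n=\cF(n,X_n)$, and suppose that $\cF_n\le\e^{-d-3}$. For $\tau\in[0,1]$ set
\[
X(\tau)=S_\tau X_n+\tau(\xi_{n+1}+\xi'_{n+1}).
\]
By Taylor's formula, $\partial_\tau X=\cA(X)+R_1+R_2$ with $R_1=\xi_{n+1}-\tau\cA'(S_\tau X_n)\xi_{n+1}$. Here
\[
E[R_1|\cG_n]=0,\qquad|R_1|\le C\si,\qquad|R_2|\le C_*\fe+C\si^2\le\e A_1,
\]
and $C_*$ depends only on the bounds in (P1) and on the functions $P,f,b$. As long as $\cF(n+\tau,X(\tau))\le\e^{-d-4}$, \eqref{s1} and \eqref{diss} give
\begin{equation}\label{dF}
\frac{d\cF}{d\tau}\le C\e^{-d}-c\e^{1+3a}\int e^{\b s}+\int G'(X)R_1e^{-\b\zeta}.
\end{equation}
The last term is at most $C\cF+C\e^{-d}$, since $\si\le\psi$ where $s\ge0$. By Gronwall's lemma on this unit interval, $\cF$ stays below $C\e^{-d-3}$. Thus \eqref{dF} holds for all $\tau\in[0,1]$.

In the conditional expectation of the last term we may replace $G'(X)$ by $G'(X)-G'(S_\tau X_n)$. Since $2\si=o(\sqrt m)$, every $u$ with $|u-X|\le2\si$ satisfies $z(u)\le\max(z(X),-R)+1$. By \eqref{G}, $G''(u)e^{-\b\zeta}\le C(e^{\b s}+1)$ for such $u$. So the conditional expectation is at most $C\si^2E[\int(e^{\b s}+1)\,|\,\cG_n]$. As $\si^2=\e^{1+4a}$, we conclude that
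\[
E[\cF_{n+1}|\cG_n]\le\cF_n+C\e^{-d}\qquad\text{on }\{\cF_n\le\e^{-d-3}\}.
\]

Lemma \ref{gen} proves the proposition up to time $n_0+n_1$. At that time it gives $X\le\a_1+O(\si)$, and hence $z\le-R$, on $\{\fd\le\de_1/2\}$. Elsewhere $\zeta\ge z(1)$. Thus $s\le0$ everywhere, and $\cF_{n_0+n_1}\le C\e^{-d}$. There are $O(\e^{-2})$ further steps. By optional stopping and Markov's inequality, $\cF_n\le\e^{-d-3}$ at all of them, except with probability $O(\e)$. Where $\fd\le-\de_2$ we have $\zeta=-R+o(1)$. There \eqref{s1} yields $X_n-\a_1\le C\sqrt m\,e^{\ga_1s_1}\to0$.
\end{proof}

\subsection{Conclusion}

Let $\cO\subset[0,\infty)\times\T^d$ be the set of points having a relatively open neighborhood $U$ and a level $\bar\a<\a_*$ such that, whp, $X_n(y)\le\bar\a$ whenever $n\ge n_*$ and $(n/K,\e y)\in U$. The set $\cO$ is deterministic and open. We record two facts.

(i) \emph{If $t>0$ and $\{t\}\times\operatorname{supp}\phi\subset\cO$, then $\lan\a^N(t),\phi(\cdot+\frac KNt\bar b)\ran\to\a_1\int\phi$ in probability.} Indeed, Lemma \ref{gen} shows that $X_{\lfloor tK\rfloor}(y)\to\a_1$ uniformly for $\e y$ near $\operatorname{supp}\phi$. By (P2) and Theorem \ref{approx}, the same holds for $\rho(tK,y-tK\bar b/\ell)$. Mollifying $\phi(\e\,\cdot)$ changes it by $o(1)$, and $\e K/\ell=K/N$.

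(ii) \emph{On each compact subset of $\{u_0<\a_*\}$, whp $X_{n_*}(v/\e)$ is bounded by a constant smaller than $\a_*$.} This follows from Theorem \ref{approx} and (P2).

\begin{proof}[Proof of Theorem \ref{main}]
Here $\fe=o(\e)$, so Proposition \ref{bar} applies with $A_2=0$ and $A_1$ arbitrarily small. Let $Z$ be the complement of $\cO$. By (ii) and the proposition, applied to a small, rapidly shrinking ball, $Z_0\subset\{u_0\ge\a_*\}$.

Let $U_t$ be a strong barrier disjoint from $Z$ at time $t_0$, and prolong it slightly beyond $t_1$. Let $\fd$ be its signed distance minus $\de_1$, modified away from $\partial U_t$ so as to be smooth. For small $\de_1$ and $A_1$, \eqref{strict} holds. By compactness, so does the hypothesis on $X_{n_0}$. The proposition shows that $\{t\}\times U_t\subset\cO$ for $t_0<t\le t_1$.

Thus $Z$ is a weak set flow, so $Z\subset Z^2$, and (i) proves the case $i=1$. The process $1-\eta$ satisfies the same assumptions with the same $\lambda_0$ and $\bar b$, which gives the case $i=2$.
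\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Now $\ell^{-2}/\e=\vartheta^{3/2}$. We can take $A_1=C\vartheta^{3/2}$ and $A_2=M(M+1)\vartheta^{3/2}/(8d)$, with $C$ independent of $M$ and $\vartheta$. Fix $M$ so large that $V:=(c_2A_2-c_1A_1)/2>0$. Apply Proposition \ref{bar} on $[0,0.04/V]$ with
\[
\fd(t,v)=|v_1-\tfrac34|-0.24-Vt,
\]
smoothed away from its zero set, and with $\de_1$ small. The initial hypothesis holds by (ii). By (i), at time $t=0.03/V$ the limiting density is $\a_1$ on $\{|v_1-\frac34|<0.27\}$. But $Z^1_t=\{|v_1-\frac34|\le0.25\}$.
\end{proof}

\section{Proof of Theorem \ref{approx}}\label{s3}

\subsection{Restarted solutions}

We return to the original frame. Let $u^0(t)=S_tu_0(\e\,\cdot)$. For $k\ge1$ and $t\ge k$, let $u^k(t)=S_{t-k}\rho(k)$ if $\rho(k)$ takes values in $I$ and $\|\rho(k)\|_{C^4}\le C_4+1$, with $C_4$ from (P1). Otherwise let $u^k\equiv\a_1$.

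Let $p=p(d)\ge21$ be a large exponent, and put
\[
\theta_0=N^{-\kappa_0/4},\qquad\theta_\infty=r^{-p-3}(\ell^{-2}+\ell^{-d/2}),\qquad\theta_k=\max(r^k\theta_0,\theta_\infty).
\]
We take $\de$ so small that $\theta_\infty\le\theta_0\le r^{p+3}$. If $\|\rho(k+1)-u^k(k+1)\|_\infty\le\theta_0$, then interpolation with $\|\rho\|_{C^5}\le Cr^{-5}$ shows that this difference is $o(1)$ in $C^4$. In that case $u^{k+1}(k+1)=\rho(k+1)$, by (P1).

Fix a grid in time and space of mesh about $N^{-10d}$, containing the half-integer times. Whp, no time interval of the grid before $TK+4$ contains two jumps. A jump changes $\rho$ by $O((r\ell)^{-d})=o(r^2\theta_\infty)$. The other quantities below have Lipschitz constants $O(N^3)$. So it suffices to prove bounds at grid points.

The following lemma is proved in Section \ref{sinit}.

\begin{lem}\label{init}
Whp, $\|\rho(t)-u^0(t)\|_\infty\le r\theta_0$ for all $t\in[\frac12,3]$.
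\end{lem}

Fix $k$ and a grid point $(t,y)$ with $t\in[k+\frac32,k+3]$. Let $\phi$ be as in (P3) for $u=u^k$, on $[k+1,t]$. Both $u^k$ and $\phi$ are determined at time $k$. For $k+1\le t'\le t$, Dynkin's formula gives
\begin{equation}\label{dyn}
\lan\eta-u^{k+1},\phi\ran(t')=\lan\eta-u^{k+1},\phi\ran(k+1)+\mathcal M+\int_{k+1}^{t'}\big(\cB_s-\mathcal R_s(u^{k+1})\big)ds .
\end{equation}
Here $\cB$ is formed with $u^k$, $\mathcal M$ is the increment of the Dynkin martingale, and
\[
\mathcal R(u)=\lan\cA(u)-\cA(u^k)-\cA'(u^k)(u-u^k),\phi\ran .
\]
We bound the terms as follows.
\begin{itemize}
\item If $u^{k+1}(k+1)=\rho(k+1)$, the first term on the right is $\lan\eta,\phi-\Psi_r*\phi\ran(k+1)$. It is negligible by (P3).
\item If $\|u-u^k\|_\infty\le C\theta_k$ and $\|u\|_{C^2}\le C$, then $|\mathcal R(u)|\le C(\theta_k^2+\varkappa\theta_k)\|\phi\|_{W^{2,1}}$. To see this, move the derivatives in the terms with $P$ and $b$ onto $\phi$, and use $\|\nabla(u-u^k)\|_\infty^2\le C\theta_k$.
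\item For an admissible test function, the martingale has jumps and predictable quadratic variation $O(\ell^{-d})$. Bernstein's inequality for martingales gives $|\mathcal M|\le\ell^{-d/2}/r$, except with conditional probability $2e^{-c/r}$.
\item Theorem \ref{BG} applies conditionally on the past at time $k$, with $\theta=\theta_k$.
\end{itemize}
By (P3), $r^{2d+10}\phi$ is admissible on $[k+1,t]$. When $t=k+3$, also $\phi/C$ is admissible on $[k+1,k+2]$. There are polynomially many choices of $k\le TK+1$, $t$, $y$ and $\a$. Hence whp the last two bounds hold for all of them, both with $t'=t$ and with $(t',t)=(k+2,k+3)$. We work on this event and on that of Lemma \ref{init}.

\subsection{The density stays close to the restarted solutions}

Suppose that $\|\rho-u^k\|_\infty\le\theta_k$ on $[k+\frac12,t]$, for a grid time $t\in[k+\frac32,k+3]$. By (P2), $\|u^{k+1}-u^k\|_\infty\le C\theta_k$ on $[k+1,k+3]$. Use \eqref{dyn} with $t'=t$ and $\a=0$. Its left side is $\rho(t,y)-u^{k+1}(t,y)$ up to a negligible error. So, for $p$ large,
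\begin{equation}\label{gain}
\|\rho(t)-u^{k+1}(t)\|_\infty\le r^{-p}(\theta_k^2+\ell^{-2}+\ell^{-d/2})\le2r^2\theta_{k+1}.
\end{equation}

We prove by induction that
\begin{equation}\label{close}
\|\rho-u^k\|_\infty\le\theta_k\quad\text{on }[k+\tfrac12,k+3].
\end{equation}
The case $k=0$ is Lemma \ref{init}. Assume \eqref{close} for $k$. Then \eqref{gain} gives $\|\rho-u^{k+1}\|_\infty\le r\theta_{k+1}$ on $[k+\frac32,k+3]$. By (P2), $\|u^{k+2}-u^{k+1}\|_\infty\le Cr\theta_{k+1}$ on $[k+2,k+4]$.

Suppose that \eqref{close} for $k+1$ holds up to a grid time $t\in[k+3,k+4]$. Then \eqref{gain}, with $k+1$ in place of $k$, and the preceding bound give
\[
\|\rho(t)-u^{k+1}(t)\|_\infty\le Cr\theta_{k+1}.
\]
So the bound $\theta_{k+1}$ persists up to the next grid time. This completes the induction.

\subsection{The recursion}

There is a constant $k_*$ such that $\theta_k=\theta_\infty$ for $k\ge k_*$. For such $k$ put $n=k+2$ and $\tilde X_n=u^{n-1}(n)$, and let $n_*=k_*+2$. The function
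\[
\omega_n:=\tilde X_{n+1}-S_1\tilde X_n=(u^{k+2}-u^{k+1})(k+3)
\]
has all derivatives bounded. Take $t=k+3$ and $|\a|\le4$ in the definition of $\phi$. Up to negligible errors,
\begin{align*}
\partial^\a\omega_n(y)&=\lan u^{k+2}-u^{k+1},\phi\ran(k+3)\\
&=\lan\rho-u^{k+1},\phi\ran(k+2)+\int_{k+2}^{k+3}\big(\mathcal R_s(u^{k+2})-\mathcal R_s(u^{k+1})\big)ds .
\end{align*}
Since $\phi(k+2)$ has bounded derivatives, we may replace $\rho$ by $\eta$ and apply \eqref{dyn} with $t'=k+2$. On $[k+1,k+2]$ the function $\phi/C$ is admissible, so no power of $r$ multiplies the term $\fg\ell^{-2}$ of Theorem \ref{BG}.

Let $\tilde\xi(y)$ be the martingale increment for $\a=0$. By linearity, $\partial^\a\tilde\xi$ is the increment for $\a$. Since $r^{-p}\varkappa\theta_\infty=o(\ell^{-2})$, we obtain
\[
\|\tilde\xi\|_{C^4}\le C\ell^{-d/2}/r,\qquad\|\omega_n-\tilde\xi\|_{C^4}\le C\fg\ell^{-2}+r^{-p}(\theta_\infty^2+\ell^{-d}).
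\]
For $d\ge3$ and $\de$ small, these bounds are $o(\e^{0.6})$ and $C\ell^{-2}$, because $\ell^{-2}=O(\e)$. We then take $a=\frac1{20}$. For $d=2$ we have $\ell^{-2}\le\e N^{-3\de_0/2}$. With $a=\min(\de_0/4,\frac1{20})$ and $\de$ small, the bounds are $o(\si)$ and $o(\si^2)$.

Let $\cG_n$ be the past of the process at time $n-1$. Then $\tilde X_n$ is $\cG_n$-measurable, while $\tilde\xi$ and $\omega_n$ are $\cG_{n+1}$-measurable, and $E[\tilde\xi|\cG_n]=0$. Let $\xi_{n+1}$ be $\tilde\xi\,\mathbf 1\{\|\tilde\xi\|_{C^4}\le\si/2\}$ minus its conditional mean. This mean is negligible in $C^4$, by the conditional Bernstein bound. Let $\xi'_{n+1}=\omega_n-\xi_{n+1}$ if this has $C^4$ norm at most $\fe$, and $\xi'_{n+1}=0$ otherwise.

Define $X_n$ by the recursion of the theorem, with $X_{n_*}=\tilde X_{n_*}$. By (P1), it takes values in $I$ and is bounded in $C^4$. Whp $X_n=\tilde X_n$ for all $n\le TK$. The last assertion of the theorem follows from \eqref{close} and (P2). \qed

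\section{Proof of the Boltzmann-Gibbs principle}\label{s4}

\subsection{Key lemmas}

Let $u:\T_\e\to I$ have bounded gradient. Put $u_x=u(x/\ell)$, and let $\nu$ be the product measure with these means. Write
\[
\bar\eta_x=\eta_x-u_x,\qquad\chi_x=u_x(1-u_x),\qquad\om_x=\bar\eta_x/\chi_x,\qquad\om_A=\prod_{x\in A}\om_x .
\]
Let $F$ be a probability density with respect to $\nu$, and let $E$ denote expectation under $F\nu$. Let $F_\La$ be the density of the marginal on $\La$, and set
\[
H_\La=\int F_\La\log F_\La\,d\nu,\quad D_{xy}(F)=\int\big(\sqrt{F(\eta^{x,y})}-\sqrt{F(\eta)}\big)^2d\nu,\quad D_\La=\sum_{\text{bonds in }\La}D_{xy}(F_\La).
\]
Fix a site $x_0$. With $\La_k=\{x:|x-x_0|\le k\}$ and $\pi_k=(1-e^{-1/\ell})e^{-k/\ell}$, define
\[
\cH=\sum_{k\ge0}\pi_kH_{\La_k},\qquad\cD=\sum_{k\ge0}\pi_kD_{\La_k}.
\]

We use the following elementary facts. By convexity, $H_\La$ and $D_{xy}(F_\La)$, for $x,y\in\La$, increase with $\La$. Since $\nu$ is a product measure, disjoint sets $B_j$ outside $\La$ satisfy
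\begin{equation}\label{super}
\sum_j(H_{\La\cup B_j}-H_\La)\le H_{\La\cup\bigcup_jB_j}-H_\La .
\end{equation}
Order the sites of $\La$ in any way, and let $m_x=E[\om_x|\text{earlier sites}]$. The chain rule for the entropy gives
\begin{equation}\label{chain}
H_\La\asymp\sum_{x\in\La}E[m_x^2].
\end{equation}
Let $V_x$ be $\om_x$ times a bounded function of the earlier sites. Split $\om_x=(\om_x-m_x)+m_x$ and use the orthogonality of martingale differences. For any matrix $k$ with operator norm $\|k\|$, this gives
\begin{equation}\label{quad}
E\sum_y\Big(\sum_{x\in\La}k_{yx}V_x\Big)^2\le C\sum_{y,x}k_{yx}^2+C\|k\|^2H_\La .
\end{equation}
Finally, the function $j_{xy}=\om_x-\om_y-(u_y-u_x)\om_x\om_y$ vanishes when $\eta_x=\eta_y$ and has $\nu$-mean zero. So it has mean zero on each orbit $\{\eta,\eta^{x,y}\}$. If $Z$ does not depend on $(\eta_x,\eta_y)$, the Cauchy--Schwarz inequality then gives
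\begin{equation}\label{ibp}
|E[Zj_{xy}]|=\frac12\Big|\int Zj_{xy}\big(F(\eta)-F(\eta^{x,y})\big)d\nu\Big|\le C\big(D_{xy}(F)\,E[Z^2]\big)^{1/2}.
\end{equation}

\begin{lem}\label{static}
Let $|a_x|\le e^{-|x-x_0|/\ell}$.

{\rm(a)} $|E\sum_xa_x\om_x|\le C(\ell^d\cH)^{1/2}$.

{\rm(b)} Let $A\subset\Z^d$ satisfy $|A|\ge2$ and $A\subset[-\ell/2,\ell/2]^d$. For every $\varsigma\in(0,1)$,
\[
\Big|E\sum_xa_x\om_{x+A}\Big|\le\varsigma\ell^2\cD+\frac C\varsigma\big(\cH+\fg\ell^{d-2}\big),
\]
where $C$ depends on $A$ only through $|A|$.
\end{lem}

\begin{proof}
By \eqref{chain} and \eqref{super}, $\sum_xe^{-|x-x_0|/\ell}(E\om_x)^2\le C\cH$. This gives (a).

For (b), partition the torus into boxes $Q$ with sides between $\ell/2$ and $\ell$, and let $Q^+$ be the $2\ell$-neighborhood of $Q$. By \eqref{super} and bounded overlap,
\[
\sum_Qe^{-\operatorname{dist}(x_0,Q)/\ell}H_{Q^+}\le C\cH,\qquad\sum_Qe^{-\operatorname{dist}(x_0,Q)/\ell}D_{Q^+}\le C\cD .
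\]
It therefore suffices to prove the estimate for $|a_x|\le\mathbf 1_Q(x)$, with $H=H_{Q^+}$ and $D=D_{Q^+}$ in place of $\cH$ and $\cD$.

Since $\ell=o(N)$, we can regard $Q^+$ as a subset of $\Z^d$. Order it by the sum of the coordinates, breaking ties lexicographically. After a translation, $0$ is the last element of $A$. Put $V_x=a_x\om_{x+A\setminus\{0\}}$.

In P\'olya's urn with one initial ball of each of $d$ colors, the vector of added balls performs a directed path in $\Z_+^d$. After $n$ steps it is uniform on $\{z\in\Z_+^d:\sum z_i=n\}$. Stop the path at an independent time that is uniform in $\{1,\dots,\lfloor\ell\rfloor\}$. Let $q(z)$ be the law of the endpoint, and let $J(e)$ be the probability of crossing the directed edge $e$. Then
\[
\sum q=1,\qquad\sum q^2\le C\fg\ell^{-2},\qquad\sum J\le\ell,\qquad\sum J^2\le C\fg .
\]
Telescoping $\om$ along the path translated by $x$, we find
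\[
\sum_xV_x\om_x=\sum_yZ_y\om_y+\sum_{e=(y,y')}Z_e(\om_y-\om_{y'}),
\]
where $Z_y=\sum_xq(y-x)V_x$ and $Z_e=\sum_xJ(e-x)V_x$. Both depend only on sites earlier than $y$. By \eqref{quad},
\[
E\sum Z_y^2\le C(\fg\ell^{d-2}+H),\qquad E\sum Z_e^2\le C\ell^2(\fg\ell^{d-2}+H).
\]
By \eqref{chain}, the first sum has expectation at most $C(H\,E\sum Z_y^2)^{1/2}$ in absolute value. In the second, write $\om_y-\om_{y'}=j_{yy'}+O(\ell^{-1})\om_y\om_{y'}$. Use \eqref{ibp} for the first part, and \eqref{chain} at the last site $y'$ for the other. The result is at most $C(\sqrt D+\sqrt H/\ell)(E\sum Z_e^2)^{1/2}$. Young's inequality finishes the proof.
\end{proof}

The next lemma takes the place of a logarithmic Sobolev inequality. Put $p_{xy}=\ell^{-d}\Psi_r((x-y)/\ell)$. We recall that, by Poisson summation, the error in a Riemann sum of mesh $1/\ell$ for a function $\phi$ is at most $C\ell^{-d-1}\|\nabla^{d+1}\phi\|_{L^1}$.

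\begin{lem}\label{lsi}
If $E(\sum_yp_{xy}\bar\eta_y)^2\le\theta^2$ for all $x$, then
\[
\cH\le Cr^2\ell^2\cD+C(\ell^d\theta^2+r^{-d}\log N).
\]
\end{lem}

\begin{proof}
Let $\La=\La_k$, $\La^+=\La_{k+\lceil r\ell\rceil}$ and $n=(r\ell)^d$. Then $|p_{xy}|\le C/n$ and $\sum_yp_{xy}=1+O(1/n)$. Give the sites independent uniform labels $t_y\in[0,1]$. Order $\La$ by the labels, and average \eqref{chain} over them.

Fix $x\in\La$ and condition on $t_x=t$. The values $t>1-1/n$ contribute $O(1/n)$, so assume $t\le1-1/n$. For $y\ne x$ put $\tilde p_y=p_{xy}\mathbf 1_{\{t_y>t\}}/(1-t)$. The definition of $j_{xy}$ can be rewritten as
\[
\bar\eta_x=\chi_xj_{xy}+(1+k_{xy}+\bar\eta_xk'_{xy})\bar\eta_y,
\]
where $k,k'$ are deterministic and are $O(r)$ when $p_{xy}\ne0$. Multiply by $\tilde p_y$ and sum over $y$. We get
\[
\bar\eta_x=\chi_x\sum_y\tilde p_yj_{xy}+\sum_yp_{xy}(1+k_{xy}+\bar\eta_xk'_{xy})\bar\eta_y+\mathrm{Err}.
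\]
For each $\eta$, the mean square of Err over the labels is at most $C/(n(1-t))$.

Now condition on the earlier sites, square, and average. When $\tilde p_y\neq0$, neither $x$ nor $y$ is earlier. Taking for $Z$ in \eqref{ibp} the conditional expectation of $j_{xy}$ shows that its mean square is at most $CD_{xy}(F_{\La^+})$. So the first sum contributes at most $C\sum_y|p_{xy}|D_{xy}(F_{\La^+})$.

Write the exchange of $x$ and $y$ as the usual product of nearest-neighbor exchanges, forward and back along a coordinate path. Each partial product changes $\nu$ by a bounded factor, since the path has length $O(\ell)$ and $u$ varies by $O(1/\ell)$ per step. Hence
\[
\sum_{x\in\La}\sum_y|p_{xy}|D_{xy}(F_{\La^+})\le C(r\ell)^2D_{\La^+}.
\]
The matrices $(p_{xy}k_{xy})$ and $(p_{xy}k'_{xy})$ have norm $O(r)$, so \eqref{quad} controls their terms. Integrating over $t$, we obtain
\[
H_\La\le C(r\ell)^2D_{\La^+}+Cr^2H_{\La^+}+C|\La|\big(\theta^2+n^{-1}\log N\big).
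\]
Sum against $\pi_k$, use $\sum\pi_k|\La_k|\le C\ell^d$, and absorb $Cr^2\cH$.
\end{proof}

We now turn to the dynamics. Let $u$ solve \eqref{pde} on $[s_0,t]$, with values in $I$ and bounded $C^3$ norm. Let $\PP$ be the law of the process on this interval, with any initial law. Let $\QQ$ be $\PP$ conditioned on an event, and put $\fh=H(\QQ|\PP)$. Thus $e^{-\fh}$ is the probability of the event. At time $s$, define $\nu$ from $u(s)$, and let $F\nu$ be the law of $\eta(s)$ under $\QQ$.

\begin{lem}[Local entropy production]\label{prod}
For every Lipschitz function $\lambda:[s_0,t]\to[0,1]$,
\[
\big[\lambda\cH\big]_{s_0}^t+c\ell^2\int_{s_0}^t\lambda\cD\,ds\le4\fh+\int_{s_0}^t\Big((\lambda'+C'\lambda)\cH+C\lambda\fg\ell^{d-2}\Big)ds .
\]
\end{lem}

\begin{proof}
The marginals of $\QQ$ are Lipschitz in time. We may assume that they are strictly positive. Indeed, mix both $\QQ$ and $\PP$ with a small multiple of the process started from the uniform law. This does not increase $\fh$, and we let the multiple tend to zero at the end.

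\emph{Step 1: an exponential martingale.} Let $F_k=F_{\La_k}$ and $\Phi=\frac\lambda4\sum_k\pi_k\log F_k$. The exponential of
\[
\big[\Phi(\eta(s))\big]_{s_0}^t-\int_{s_0}^te^{-\Phi}(\partial_s+\cL)e^\Phi\,ds
\]
has $\PP$-mean one. By the entropy inequality, this expression has $\QQ$-mean at most $\fh$. Moreover $E[\partial_s\log F_k]=-\int F_k\,\partial_s\log\nu\,d\nu$.

For a transition $\eta\to\eta'$, write $\nabla G=G(\eta')-G(\eta)$ and $Y_k=\nabla\log F_k$. Let $B$ consist of the sites that change and those on which the rate depends. For an exchange, call $k$ \emph{interior} if $B\subset\La_k$. Call $k$ a \emph{boundary} index if it is not interior and the bond meets $\La_k$. For all other $k$ we have $Y_k=0$. There are at most $R_0$ boundary indices, where $R_0$ is a constant exceeding the diameter of $B$. Put $\varrho=R_0/\ell$. Since $\pi_k\le1/\ell$, convexity gives
\begin{equation}\label{split}
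4(e^{\nabla\Phi}-1)\le\lambda\sum_{k\text{ interior}}\pi_k\,2(e^{Y_k/2}-1)+\lambda\sum_{k\text{ boundary}}\pi_k\frac{e^{\varrho Y_k}-1}\varrho .
\end{equation}
For a flip we use the first form for all $k$.

Fix $k$ and a transition with rate $\hat c$, not including the factor $\ell^2$. Put $G=F_k$ and $F^+=F_{\La_k\cup B}$. Then $F^+\le CG$, and
\[
\de_B:=\int(\sqrt{F^+}-\sqrt G)^2d\nu\le H_{\La_k\cup B}-H_{\La_k}.
\]
Let $\mathcal T$ be the expectation of $\hat c$ times the factor multiplying $\lambda\pi_k$ in \eqref{split}. We compare $\mathcal T$ with $\int\hat c\,\nabla G\,d\nu$.

\emph{Step 2: interior exchanges and flips.} In these cases
\[
\mathcal T-\int\hat c\,\nabla G\,d\nu=-\int\hat c\,(\nabla\sqrt G)^2d\nu+2\int(F^+-G)\,\hat c\,\frac{\nabla\sqrt G}{\sqrt G}\,d\nu .
\]
For interior exchanges $F^+=G$. After summation with the weights $\ell^2\pi_k$, they contribute at most $-c\ell^2\cD$. For flips the right side is at most $C\de_B$. By \eqref{super} and a coloring of the sets $B$, flips contribute at most $C'\cH$ in total.

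\emph{Step 3: boundary exchanges.} Consider an orbit $\{\eta,\eta'\}$, labeled so that $Y=\log(G(\eta')/G(\eta))\ge0$. Primes denote values at $\eta'$. Write
\[
\nu'=(1+\iota)\nu,\qquad\tilde Y=\frac{1-e^{-\varrho Y}}\varrho\in[0,Y],\qquad\Xi=\sqrt{G'}-\sqrt G .
\]
Then $|\iota|\le C/\ell$ and $\Xi\ge\frac12Y\sqrt G$. The rate is the same at both points, by (4). The contribution of the orbit to $\mathcal T-\int\hat c\,\nabla G\,d\nu$ is exactly $\hat c\nu$ times
\[
\tilde YF^+(e^{\varrho Y}-1)+(1+\iota)\tilde Y(F^+-F^{+\prime})+\iota\big(G'-G-\tilde YF^+\big).
\]
The first term is at most $C\varrho\,\Xi^2$. The second is at most $C\Xi\,|\nabla\sqrt{F^+}|$. Since $|e^Y-1-\tilde Y|\le C(e^{Y/2}-1)^2$, the third is at most $C\ell^{-1}(\Xi^2+\Xi\,|\sqrt{F^+}-\sqrt G|)$.

Let $D$ denote $D_{xy}$ for this bond. The triangle inequality gives $D(G)\le C(D(F^+)+\de_B)$. So for fixed $\varsigma\in(0,1)$,
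\[
\mathcal T-\int\hat c\,\nabla G\,d\nu\le C\Big(\sqrt{D(G)D(F^+)}+\frac{D(G)+\de_B}\ell\Big)\le C\varsigma\ell\,D(F^+)+\frac C{\varsigma\ell}\de_B .
\]
Each bond has at most $R_0$ boundary indices, and $\pi_k\le C\ell^{-1}\sum_{j\ge k+R_0}\pi_j$. Hence the $\pi_k$-weighted sum of the terms $D(F^+)$ is at most $C\cD/\ell$. By \eqref{super}, the weighted sum of the terms $\de_B$ is at most
\[
C\sum_k\pi_k(H_{\La_{k+R_0}}-H_{\La_k})\le C\cH/\ell .
\]
After multiplication by $\ell^2$, boundary exchanges contribute at most $C\varsigma\ell^2\cD+C\cH/\varsigma$. We take $\varsigma$ small enough to absorb the first term by Step 2.

\emph{Step 4: the main term.} The comparison terms, together with the time derivative, add up to
\[
\sum_k\pi_k\int F_k\,\big(\cL^*\mathbf 1-\partial_s\log\nu\big)\,d\nu ,
\]
where $\cL^*$ is the adjoint in $L^2(\nu)$. With $\mu_x=\log(u_x/(1-u_x))$ we have
\[
L_K^*\mathbf 1=\sum_{\{x,y\}}c_{x,y}\big(e^{(\mu_y-\mu_x)(\eta_x-\eta_y)}-1\big).
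\]
Expand the exponential. By (5) and a summation by parts, the linear term is a sum of the $\tau_xh_i$ times second differences of $\mu$. Thus $\ell^2L_K^*\mathbf 1$ is a sum over $x$ of uniformly bounded local functions. The same is true of $L_G^*\mathbf 1$ and $\partial_s\log\nu$. The number of sites on which each function depends is bounded independently of $M$. Expanding in the basis $\om_A$, we get
\[
\cL^*\mathbf 1-\partial_s\log\nu=\sum_x\big(E^\nu[\cL\eta_x]-\partial_su_x\big)\om_x+\sum_{|A|\ge2}\sum_xa_{A,x}\,\om_{x+A},
\]
with at most $C$ sets $A$, each of size at most $C$, and with $|a_{A,x}|\le C$. By (5),
\begin{equation}\label{Leta}
\cL\eta_x=\ell^2\sum_i(\tau_{x+e_i}h_i-2\tau_xh_i+\tau_{x-e_i}h_i)+\tau_xg .
\end{equation}
As a function of $x/\ell$, $E^\nu[\tau_xh_i]-P(u)$ is $O(1/\ell)$ in $C^2$. So by \eqref{pde} the coefficient of $\om_x$ is at most $C'/\ell$ in absolute value.

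Finally, $\int F_k\om_A\,d\nu=\mathbf 1_{\{A\subset\La_k\}}E[\om_A]$. Summing over $k$ therefore multiplies each coefficient by a weight of at most $Ce^{-|x-x_0|/\ell}$. By Lemma \ref{static}, the main term is at most $\varsigma\ell^2\cD+C\fg\ell^{d-2}+C'\cH$ for any fixed small $\varsigma$. Collecting the four steps proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{BG}}

We work on $[\frac12,t]$, where all derivatives of $u$ are bounded by (P1). Let $x_0$ be a site nearest to $\ell y_0$. Taylor's formula, \eqref{dh} and the definitions of $b$ and $\varkappa$ give
\begin{align*}
E^\nu[\tau_xh_i]&=P(u)+O(\ell^{-2}),\\
E^\nu[\tau_xg]&=f(u)+\ell^{-1}b(u)\cdot\nabla u-\varkappa|\nabla u|^2+O(\ell^{-2}),
\end{align*}
at the point $x/\ell$. The constants are independent of $M$, because in Example \ref{ex}(b)
\[
\big|E^\nu[\tau_x\Theta]-4M(M+1)\ell^{-2}|\nabla u|^2\big|\le C'\ell^{-3}.
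\]

Use \eqref{Leta}, sum by parts, and expand $\cB_s$ in the basis $\om_A$. By the formulas above and the bound on Riemann sums, the constant term is $O(\ell^{-2})$. In degree one, $P'(u)\Delta\phi+f'(u)\phi$ cancels, leaving coefficients of size at most $C'\ell^{-d-1}e^{-|x-x_0|/\ell}$. The terms of higher degree involve at most $C$ sets $A$, with coefficients of size at most $C\ell^{-d}e^{-|x-x_0|/\ell}$. By Lemma \ref{static}, for every $F$,
\begin{equation}\label{EB}
|E[\cB_s]|\le C\fg\ell^{-2}+\ell^{-d}\big(C\ell^2\cD+C'\cH\big).
\end{equation}

Split the event of the theorem according to the sign of the integral. Suppose that one part has probability greater than $e^{-1/r}$, and condition on it. Then $\fh\le1/r$. Under $\QQ$, at all times and sites,
\[
\Big|\sum_yp_{xy}\bar\eta_y\Big|\le\theta+C(r\ell)^{-d-1}.
\]
So Lemma \ref{lsi} gives
\[
\cH\le Cr^2\ell^2\cD+C\Sigma,\qquad\Sigma:=\ell^d\theta^2+r^{-d}\log N .
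\]
Apply Lemma \ref{prod} with $s_0=\frac12$ and $\lambda(s)=\exp(-(1-s)_+/r)$. Since $\cH\le C\ell^d$ always holds, $\lambda(\frac12)\cH(\frac12)$ is negligible. Since $\lambda'\le\lambda/r$, the term $(\lambda'+C'\lambda)\cH$ is at most $C\lambda(r\ell^2\cD+\Sigma/r)$. Its first part is absorbed on the left. Using the bound on $\cH$ once more, we obtain
\[
\int_1^t(\ell^2\cD+C'\cH)\,ds\le C\fg\ell^{d-2}+C\Sigma/r .
\]
By \eqref{EB}, the $\QQ$-mean of $\int_1^t\cB_s\,ds$ is at most $C\fg\ell^{-2}+C\ell^{-d}\Sigma/r$ in absolute value. This contradicts the definition of $\QQ$ if the constant in the theorem is large enough. \qed

\subsection{Proof of Lemma \ref{init}}\label{sinit}

First let the initial law be $\nu_0^N$. Fix a grid point $(t,y)$ with $t\in[\frac12,3]$, and let $x_0$ be a site nearest to $\ell y$. Let $\QQ$ be the law conditioned on $|\rho(t,y)-u^0(t,y)|>r\theta_0/2$, and take $u=u^0$. Then $\cH(0)\le\fh$. Lemma \ref{prod} with $\lambda=e^{-C's}$ gives $\cH(t)\le C'(\fh+\fg\ell^{d-2})$. By \eqref{quad} for a matrix with a single row,
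\[
r^2\theta_0^2\le C(r\ell)^{-d}(1+\cH(t))\le C'(r\ell)^{-d}(\fh+\fg\ell^{d-2}).
\]
Recall that $\theta_0^2=N^{-\kappa_0/2}\ge N^{-1/4}$ and $\ell^{-2}=O(N^{-2/3})$. For small $\de$ it follows that $\fh\ge2N^{-2\kappa_0/3}\ell^d$.

Hence the union of these events over the grid has probability at most $\exp(-N^{-2\kappa_0/3}\ell^d)$. Condition (IC) says that $H(\mu^N|\nu_0^N)=O(N^{-\kappa_0}\ell^d)$. By the entropy inequality, the probability of the union under the initial law $\mu^N$ is at most
\[
\frac{\log2+H(\mu^N|\nu_0^N)}{N^{-2\kappa_0/3}\ell^d}\longrightarrow0 .
\]
The passage from the grid to all $(t,y)$ was explained in Section \ref{s3}. \qed

\end{document}
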